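# On self-avoiding polygons and walks: a closing exponent above one via entropy and switching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge 3$, and consider the uniform law on $n$-step self-avoiding walks from the origin in $\mathbb Z^d$. We prove that, for some $c>0$, the walk ends beside the origin with probability at most $n^{-1-c}$ for a set of odd $n$ of positive upper density. The same bound holds on every large dyadic scale when lengths are averaged with critical weights. If the counting exponent of walks exists, the closing probabilities are therefore summable. In dimensions three and four, the best earlier bound known to us is $n^{-1/2+o(1)}$. The proof combines a multi-scale entropy argument, a statistical estimate, and an operation that slides two polygons together and switches them.

## 1. Introduction

Self-avoiding walk is the standard lattice model of a polymer in a good solvent. The lace expansion describes it in five or more dimensions. In lower dimensions, even rough bounds on its critical exponents are hard to obtain; see [2, 14]. This article concerns the chance that a long walk ends beside its starting point.

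### 1.1. The model

A self-avoiding walk of length $n$ is a sequence of $n+1$ distinct points of $\mathbb Z^d$ in which consecutive points are neighbours. Let $c_n$ be the number of such walks that start at the origin, and let $\mathsf W_n$ be the uniform law on them. A walk *closes* if its endpoints are neighbours. A *polygon* is a cycle of the lattice, and $p_n$ is the number of polygons with $n$ edges, up to translation.

### 1.2. The closing probability as a ratio

Removing an edge from an oriented polygon leaves a closing walk. Hence, for odd $n\ge3$,
$$\mathsf W_n(\text{closes})=\frac{2(n+1)p_{n+1}}{c_n}.\tag{1.1}$$
With $\mu=\lim c_n^{1/n}$, we use the classical bounds [14, Chapters 1 and 3]
$$c_{n+m}\le c_nc_m,\qquad c_n\ge\mu^n,\qquad p_n\le(d-1)\mu^n.\tag{1.2}$$

### 1.3. Corrections to exponential growth

Write $a_n=c_n\mu^{-n}=n^{\xi_n}$ and, for even $n$, $p_n\mu^{-n}=n^{-\theta_n}$. The sequences $\xi_n$ and $\theta_n$ are expected to have limits $\xi$ and $\theta$. In that case the closing probability is $n^{-\psi+o(1)}$, with *closing exponent* $\psi=\theta+\xi-1$.

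### 1.4. Earlier bounds on the closing probability

Duminil-Copin, Glazman, Hammond and Manolescu [4] proved the upper bound $n^{-1/4+o(1)}$ for all $d\ge2$. Hammond [7] developed their argument into the snake method and obtained $n^{-1/2+o(1)}$.

For $d=2$, Madras [13] and Hammond [6] bounded $p_n$ by joining polygons. In [8], Hammond combined joining with the snake method to reach $n^{-4/7+o(1)}$ on a set of positive upper density. He also showed that $\theta+\xi\ge5/3$ if both limits exist.

For $d\ge3$, joining gives $n^{-1+1/d+o(1)}$ at most lengths for a variant of the model [5]. For $d\ge5$, Hara and Slade [9] proved that $\sum_n n^a\,\mathsf W_n(\text{closes})<\infty$ when $a<d/2-1$. The recent advances [1, 12] bound $c_n$ from above, so they do not improve upper bounds on (1.1).

### 1.5. The main result

**Theorem 1.1.** *Let $d\ge3$. There is $c=c(d)>0$ such that the following hold.*

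1. *The odd $n$ for which $\mathsf W_n(\text{closes})\le n^{-1-c}$ form a set of positive upper density.*
2. *For all large $N$,*
$$\sum_{N\le n\le 2N}2n\,p_n\mu^{-n}\le N^{-1-c}\sum_{n\le4N}c_n\mu^{-n}.$$
3. *If $\xi$ exists in $[0,\infty]$, then $\sum_n\mathsf W_n(\text{closes})<\infty$. If $\theta$ also exists, then $\theta+\xi\ge2+c$.*

The theorem is new for $d=3$ and $d=4$.

The exponent one is a natural barrier. If the walk has diameter $n^{\nu}$, hyperscaling predicts that $\psi=d\nu+\xi$. The elementary inequalities $\nu\ge1/d$ and $\xi\ge0$ then give exactly $\psi\ge1$. To go further, one must exclude a walk that nearly fills space and whose ends barely repel each other.

Our constant $c$ is very small, whereas $\psi$ is predicted to be about $1.92$ for $d=3$ and $2$ for $d=4$. We do not obtain the bound at every length, and the proof does not cover $d=2$.

### 1.6. Entropy and switching in combination

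We start from a random polygon and construct a random walk of much larger entropy. The first attempt is to delete an arc of random length. If this gains too little, we show that the polygon is rigid: the shape of a stretch reveals much about its position. We then slide two such polygons together and switch them. Rigidity makes the switch cheap to undo.

**Structure of the paper.** Section 2 fixes notation. Sections 3 and 4 supply a geometric and a statistical tool, and Section 5 describes the argument informally. Section 6 reduces the theorem to one proposition. Its proof has three steps, which are stated in Section 7 and carried out in Sections 8–10.

**Borrowed ideas.** Sliding polygons into contact is Madras' idea [13]. The study of conditional laws along a polygon comes from the snake method [4, 7, 8]. We select good scales by the entropy chain rule, as in the local entropy averages of Hochman and Shmerkin [10]. Section 4 uses the Hellinger distance in the manner of Le Cam [11]. Apart from (1.2), the proof uses only the Loomis–Whitney inequality and textbook facts about entropy [3].

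## 2. Some general notation and tools

The symbol $[a,b]$ denotes an interval of integers. Diameters are measured in the supremum norm. Constants $C$ depend only on $d$ unless we say otherwise. A *plane* is a two-dimensional affine subspace of $\mathbb R^d$.

### 2.1. Entropy

We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy, with natural logarithms. For a finitely valued $X$ and a $\sigma$-field $\mathcal A$, set
$$\iota(X\mid\mathcal A)=-\log\mathbb P(X=x\mid\mathcal A)\big|_{x=X}.$$
Its mean is $H(X\mid\mathcal A)$. By Gibbs' inequality, this mean is at most $\mathbb E[-\log q(X)]$ for any $\mathcal A$-measurable probability mass function $q$.

**Lemma 2.1.** *Let $i=\iota(X\mid\mathcal A)-\iota(X\mid\mathcal A,Y)$.*

1. *We have $\mathbb E\,i_-\le1$ and $\mathbb E\,i_+\le I(X;Y\mid\mathcal A)+1$.*
2. *If $Y$ takes at most $n$ values, then $\mathbb E(i-\log n)_+\le1$.*
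3. *If $A$ is an $\mathcal A$-measurable set of at most $n$ points, then $\mathbb E[(\iota(X\mid\mathcal A)-\log n)_+;X\in A]\le1$.*

*Proof.* We have $\mathbb E\,i=I(X;Y\mid\mathcal A)$ and $\mathbb E e^{-i}\le1$. In case 2, $\mathbb Ee^{i}\le n$. In case 3, $\mathbb E[e^{\iota(X\mid\mathcal A)};X\in A]\le n$. Now use $t_+\le e^t$. ∎

The Hellinger distance is defined by $h(f,f')^2=1-\sum\sqrt{ff'}$. It is a metric, and $1-h^2$ is multiplicative over products. Total variation distance is at most $\sqrt2\,h$.

### 2.2. Excess entropy

We identify a walk with its sequence of steps. A *rooted polygon* is the sequence of steps of an oriented polygon read from one of its vertices. There are $2np_n$ rooted polygons of length $n$.

For a random walk or rooted polygon $\omega$, of possibly random length $|\omega|$, define
$$\mathcal E(\omega)=H(\omega)-\mathbb E|\omega|\,\log\mu .$$
If $\omega$ is a self-avoiding walk of length at most $4N$, then
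$$\mathcal E(\omega)\le H(|\omega|)+\mathbb E\log a_{|\omega|}\le\log\sum_{n\le4N}a_n.\tag{2.1}$$

### 2.3. Stationary paths

A *stationary path* is a random nearest-neighbour path $(X_t)_{t\in\mathbb Z}$ with $X_0=0$ whose sequence of steps is stationary. Let $\mathcal F_t$ be generated by the steps up to time $t$. Let $\mathcal P_k$ be the sequence of $k$ steps ending at time $0$. For a given integer $M$, put
$$Z_t=(X_{t+s})_{0\le s\le M},\qquad S_w(t)=(X_{t+s}-X_t)_{0\le s\le w}.$$
Thus $Z_t$ records the position of a stretch of path, while $S_w(t)$ records only a shape. Neither records $t$.

With $T$ uniform on $[1,M]$ and independent of $X$, define
$$\Psi=I\big(T,X_{[0,T]}\,;\,Z_T\mid\mathcal F_0\big).$$

## 3. Sliding two polygons into contact

Let $\mathfrak G$ be the group of signed permutations of the coordinates. Given two polygons and a coordinate axis, an *offset* is a lattice translation orthogonal to the axis that makes the projections of the polygons along the axis meet.

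Given an offset, bring the second polygon in along the axis from $+\infty$. Stop when one of its vertices $y$ is first directly above a vertex $x$ of the first polygon. The polygons are then disjoint, and $xy$ is a lattice edge. Ties are broken by a fixed rule.

**Lemma 3.1.** *Let $d\ge3$. Let $\phi,\phi'$ be polygons of length at least $N$ and diameter at least $r$. There is a nonempty set $\Sigma\subset\mathfrak G$ with two properties.*

1. *For every $g\in\Sigma$, some axis gives $\phi$ and $g\phi'$ at least $C^{-1}\max\{r^2,N^{2/3}\}$ offsets.*
2. *For any two-dimensional linear subspaces $E,E'$, a proportion at least $1/18$ of the elements $g\in\Sigma$ satisfy $gE'\ne E$.*

*Proof.* Choose chords $u$ of $\phi$ and $u'$ of $\phi'$ of Euclidean length at least $r$. For uniform $g\in\mathfrak G$, the mean of $\langle u,gu'\rangle^2$ is $|u|^2|u'|^2/d$. Hence
$$\Sigma=\{g:\langle u,gu'\rangle^2\le\tfrac34|u|^2|u'|^2\}$$
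contains at least $5/9$ of $\mathfrak G$. The group leaves no two-dimensional subspace invariant, so at most half of its elements satisfy $gE'=E$. This proves property 2.

For $g\in\Sigma$, the projections $\bar u,\bar u'$ of $u,gu'$ to some coordinate plane satisfy $|\det(\bar u,\bar u')|\ge r^2/C$. The projected polygons contain lattice paths $A$ and $B$ with displacements $\bar u$ and $\bar u'$.

For any $z\in\mathbb Z^2$, the periodic extensions of $A$ and $B+z$ stay near two non-parallel lines. They therefore share a vertex. So $A-B$ meets every coset of $\mathbb Z\bar u+\mathbb Z\bar u'$, and $|A-B|\ge r^2/C$. Any axis outside this coordinate plane gives at least that many offsets.

By the Loomis–Whitney inequality, some axis projection of $\phi$ has at least $N^{(d-1)/d}\ge N^{2/3}$ points. This axis gives at least $N^{2/3}$ offsets. ∎

## 4. Estimating a common translation

Let $(Y_i,S_i)$, $1\le i\le K$, be independent and finitely valued, with $Y_i\in\mathbb Z^d$. They need not have the same law. An observer sees them up to a common translation, that is, sees
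$$\mathcal D=(S_1,\dots,S_K,\;Y_2-Y_1,\dots,Y_K-Y_1).$$
Let $i$ be an independent uniform index. Define the *gain*
$$G=\iota(Y_i\mid i,S_i)-\iota(Y_i\mid i,\mathcal D).$$

**Lemma 4.1.** *Fix $\eta\in(0,1/10)$ and $k\in\{2,3\}$. There is an affine subspace $A_k$ of dimension $k-1$, determined by $(i,\mathcal D)$, such that*
$$\mathbb P\big(G\le(k/2-\eta)\log K,\ Y_i\notin A_k\big)\le\epsilon(K).$$
*Here $\epsilon(K)\to0$ as $K\to\infty$, uniformly in the laws of the pairs.*

*Proof.* Let $f_i$ be the mass function of $x_i=(Y_i,S_i)$. Write $x=(x_1,\dots,x_K)$ and $f=\prod f_i$. Adding $u\in\mathbb Z^d$ to $x$ or to $x_i$ means translating the $Y$-coordinates. Set
$$\pi_x(u)=\frac{f(x+u)}{\sum_vf(x+v)},\qquad \pi^i_x(u)=\frac{f_i(x_i+u)}{\sum_vf_i(x_i+v)}.$$
Then $G=\log(\pi_x(0)/\pi^i_x(0))$. Let $\gamma=(k/2-\eta)\log K$, and let $\mathcal S$ be the set of $x$ for which $G\le\gamma$.

Let $h_i(u)$ be the Hellinger distance between $f_i$ and its translate by $u$. For large $K$, the symmetric set
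$$B=\Big\{u:\sum_{i}h_i(u)^2\le2\log K+1\Big\}$$
is finite.

Draw $u$ from $\pi_x$, and put $x'=x+u$. Given $(i,\mathcal D)$, the variables $x$ and $x'$ are independent and identically distributed. Let $Q(u)=\prod_{j\ne i}f_j(x_j+u)/f_j(x_j)$. If $x\in\mathcal S$, then $\pi_x(u)\le e^\gamma\pi^i_x(u)Q(u)$.

Exchanging $x$ and $x'$ inverts $Q$. For $u\notin B$, the variable $Q(u)^{1/2}$ is independent of $x_i$ and has mean $\prod_{j\ne i}(1-h_j(u)^2)\le K^{-2}$. Therefore
$$\begin{aligned}\mathbb P(x,x'\in\mathcal S,\ u\notin B)&\le2\,\mathbb P(x\in\mathcal S,\ u\notin B,\ Q(u)\le1)\\&\le2e^\gamma\,\mathbb E\sum_{u\notin B}\pi^i_x(u)Q(u)^{1/2}\le2K^{-1/2}.\end{aligned}\tag{4.1}$$

*Suppose that $B$ lies in a subspace of dimension $k-1$.* Let $A_k$ be the coset of this subspace that maximizes $\mathbb P(x\in\mathcal S,Y_i\in A_k\mid i,\mathcal D)$. The conditional probability that $x$ and $x'$ lie in $\mathcal S$ and give different cosets is at least $\mathbb P(x\in\mathcal S,Y_i\notin A_k\mid i,\mathcal D)^2$. The claim follows from (4.1) and Jensen's inequality.

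*Suppose that $B$ spans at least $k$ dimensions.* We show that $\mathbb P(x\in\mathcal S)$ is small. Choose from $B$ a basis $u_1,u_2,\dots$ of its span that has maximal volume. By Cramer's rule, the coordinates of points of $B$ in this basis have absolute value at most one.

Put $n=\lceil K^{1/2-\eta/8}\rceil$. Consider the $n^k$ vectors $v=3\sum_{l\le k}n_lu_l$ with $0\le n_l<n$. The sets $v+B$ are disjoint. Each such $v$ satisfies
$$\mathbb E\,h_i(v)\le Cn\sqrt{(\log K)/K}\longrightarrow 0.$$

Let $b=K^{-k/2+\eta/2}$. At most $1/b$ of these vectors satisfy $\pi^i_x(v+B)>b$. Since $\pi^i_x(v+B)=\pi^i_{x+v}(B)$, averaging over $v$ gives
$$\mathbb P\big(\pi^i_x(B)>b\big)\le\frac1{bn^k}+Cn\sqrt{(\log K)/K}\longrightarrow0 .$$

Finally, let $\mathcal S'=\mathcal S\cap\{\pi^i_x(B)\le b\}$. If $x'\in\mathcal S$, then $\pi_x(u)\le e^\gamma\pi^i_x(u)$. Together with (4.1), this yields
$$\mathbb P(x\in\mathcal S')^2\le\mathbb P(x,x'\in\mathcal S')\le2K^{-1/2}+e^\gamma b\longrightarrow0.\qquad∎$$

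## 5. An impression of the main proof

This section is informal and is not used later.

Delete from a random polygon an arc whose length is uniform up to $M$, where $M$ is slightly smaller than the polygon's length $N$. The possible cuts end at distinct points. Deletion therefore produces about $M$ times as many walks as there are rooted polygons. This is the source of the exponent one.

Suppose that nothing more is gained. Then the deleted arc says almost nothing about the path that follows, beyond how far that path has advanced. The polygon follows a route laid out beforehand, and its deviations from the route are forgotten.

Two polygons of diameter $R$ can be slid together in about $\max\{R^2,N^{2/3}\}$ ways. We open each polygon and switch the strands at the contact. To undo the switch, it is enough to know the displacement across one opening. So we must count the plausible values of this displacement, given the shapes on its two sides.

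Since deviations are forgotten, successive stretches of path are independent measurements of one unknown translation. Pass from a scale to one that is $L$ times larger. Forgetting the past multiplies the number of candidates by $L$. The new measurements divide it by $L^{1/2}$ for each of the $k$ dimensions in which it is uncertain. One of these factors is spent on estimating the time.

The net factor is thus at most $L^{1/2}$ when $k\ge2$, and at most one when $k\ge3$. When $k\le1$, there are only about $R$ candidates. This leaves at most $\sqrt{RN}$ candidates, which is at most the number of slides.

A margin comes from the largest scales. If $k\ge3$ is typical there, the bound improves. If it is not, the candidates often lie in a plane, and the second polygon provides a different plane. For $d=2$ there are only about $R$ slides, and the comparison fails.

## 6. Proving Theorem 1.1

Call a random rooted polygon *stationary* if, given the oriented polygon, its root is uniform.

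**Proposition 6.1.** *Let $d\ge3$. There are $c\in(0,1/4)$ and $C_0$ such that the following holds for large $N$. Suppose that $a_n\le N^8$ for $n\le4N$. Let $\Gamma$ be a stationary rooted polygon with length in $[N,2N]$. Then there is a random self-avoiding walk $\omega$ of length at most $4N$ such that*
$$\mathcal E(\omega)\ge\mathcal E(\Gamma)+(1+4c)\log N,\qquad\max_n\mathbb P(|\omega|=n)\le C_0\max_n\mathbb P(|\Gamma|=n).$$

*Proof of Theorem 1.1(2).* If $\sum_{n\le4N}a_n>N^4$, the claim follows from (1.2). Otherwise, give each rooted polygon with length in $[N,2N]$ a probability proportional to $\mu^{-|\Gamma|}$. Then $\mathcal E(\Gamma)$ is the logarithm of the left-hand side of the claim. Apply the proposition and (2.1). ∎

*Proof of Theorem 1.1(3).* If $\xi=\infty$, use (1.1) and (1.2). Otherwise $a_n=n^{\xi+o(1)}$. By part 2, the closing probabilities with $n+1\in[N,2N]$ then sum to at most $N^{-c+o(1)}$. Both assertions follow. ∎

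*Proof of Theorem 1.1(1).* Measure densities within the odd integers. Call $n$ *slow* if $\mathsf W_n(\text{closes})>n^{-1-c}$. Suppose, for a contradiction, that the slow integers have density one.

For slow $n$, (1.1) and (1.2) give $a_n\le Cn^3$. Every large even integer is a sum of two slow integers. By submultiplicativity, $a_n\le Cn^6$ for all $n\ge1$.

Let $q=\lceil7/c\rceil$. For $0\le i\le q$, let $A_i$ be the set of odd $n$ with $a_n\ge n^{7-ic}$, and let $d_i$ be its upper density. Then $d_0=0$ and $d_q=1$. Fix a small $\varepsilon>0$, and take the least $i$ with $d_i\ge\varepsilon^{q-i}$. Then $d_{i-1}<\varepsilon d_i$.

For infinitely many $N$, at least $d_iN/8$ slow integers $n\in A_i$ satisfy $n+1\in[N,2N]$. Choose one of them uniformly, and let $\Gamma$ be a uniform rooted polygon of length $n+1$. By (1.1),
$$\mathcal E(\Gamma)\ge(7-ic-c)\log N-O(1).$$

Let $\omega$ be the walk given by the proposition. The probability that $|\omega|$ or $|\omega|-1$ belongs to $A_{i-1}$ is at most $C\varepsilon$. Outside this event, $a_{|\omega|}\le CN^{7-(i-1)c}$. So (2.1) gives
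$$\mathcal E(\omega)\le(8-ic+c+C\varepsilon)\log N+O(1).$$
Hence $4c\le2c+C\varepsilon$, which is false for small $\varepsilon$. ∎

## 7. Three steps to the proof of Proposition 6.1

Put $\sigma=10^{-4}$. Proposition 7.2 below supplies constants $L$ and $\delta_0$. Set
$$\delta=\min\{\delta_0/4,10^{-7}\},\qquad c=\delta/8,\qquad N_1=\lceil N^{1-\delta/2}\rceil.$$
Let $M$ be the largest power of $L$ not exceeding $N^{1-\delta}$.

We may assume that the diameter of $\Gamma$ lies between $RN^{-\delta}$ and $R$ for a fixed $R$, provided that we find $\omega$ with $|\omega|\le4N$ and
$$\mathcal E(\omega)\ge\mathcal E(\Gamma)+(1+\delta)\log N,\qquad\max_n\mathbb P(|\omega|=n)\le\max_n\mathbb P(|\Gamma|=n)+\frac1N.\tag{7.1}$$
Indeed, a bounded number of such ranges cover all diameters. Condition $\Gamma$ on its range, and mix the resulting walks. This loses $O(1)$ in the first bound and a bounded factor in the second.

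Tracing $\Gamma$ periodically gives a stationary path $X$. For $w\le M$, let $T$ be an independent uniform element of $[1,w]$. Let $\alpha_w$ be the walk traced between times $T$ and $|\Gamma|$. It satisfies the second bound in (7.1).

### 7.1. Step one: deleting an arc

**Proposition 7.1.**

1. *Uniformly in $w\le M$, we have $\mathcal E(\alpha_w)\ge\mathcal E(\Gamma)+\log w-o(1)$.*
2. *Suppose that $\alpha_M$ fails (7.1). Then there are $\ell\le2N_1$ and a stationary path $\tilde X$ with three properties.*
   - *Any $\ell+2M$ consecutive steps have the same law for $\tilde X$ as for $X$.*
   - *For $\tilde X$, we have $I(\tilde X_{[0,2M]};\mathcal F_0\mid\mathcal P_\ell)=o(1)$.*
   - *For $\tilde X$, we have $\Psi\le(1+\delta_0)\log M$.*

### 7.2. Step two: shape reveals position

The next result concerns arbitrary stationary paths.

**Proposition 7.2.** *Let $d\ge3$. There are an integer $L$ and $\delta_0>0$ such that the following holds for every large power $M$ of $L$. Let $X$ be a stationary path in which any $2M$ consecutive steps form a self-avoiding walk of diameter at most $R$. Suppose that $\Psi\le(1+\delta_0)\log M$.*

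*Then there is an integer $w$ with $M^{1-\sigma}\le w\le M$ for which one of the following holds. Here $T$ is uniform on $[1,w]$ and $\iota=\iota(X_T\mid\mathcal F_0,S_M(T))$.*

**(A)** *We have $w=M$ and $\mathbb E\,\iota\le\frac12\log(RM)-\frac\sigma5\log M$.*

**(B)** *We have $\mathbb E\big(\iota-\frac12\log(RM)\big)_+\le\frac\sigma{20}\log M$. Moreover, with probability at least $1/7$, the point $X_T$ lies in a union of at most $L$ planes determined by $\mathcal F_0$ and $S_M(T)$.*

### 7.3. Step three: switching

When $\alpha_M$ fails (7.1), we switch two copies of $\alpha_w$. We show that one of the two resulting walks satisfies (7.1).

## 8. Step one: the proof of Proposition 7.1

Let $h_k$ be the conditional entropy of a step of $X$ given the preceding $k$ steps. This sequence is non-increasing. For $1\le k<N$ we have $kh_k\le\log c_k$, so
$$h_k\le\log\mu+\frac{8\log N}k.\tag{8.1}$$

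Let $Y=(X_1,\dots,X_T)$ be the deleted arc. For $N_1\le k\le2N_1$,
$$H(Y\mid\mathcal P_k)\le\log w+h_k\,\mathbb ET\le\log w+\mathbb ET\log\mu+o(1).\tag{8.2}$$
The pairs $(\Gamma,T)$ and $(\alpha_w,Y)$ determine each other. Therefore
$$H(Y\mid\alpha_w)=\mathcal E(\Gamma)-\mathcal E(\alpha_w)+\log w+\mathbb ET\log\mu.\tag{8.3}$$
Note that $\alpha_w$ determines $\mathcal P_k$ and $Z_T$, because $X_T$ is minus the sum of its steps.

The points $X_1,\dots,X_w$ are distinct, so $H(X_T\mid\mathcal P_k)\ge\log w$. As $X_T$ is a function of $Y$,
$$H(Y\mid\alpha_w)\le H(Y\mid\mathcal P_k)-H(X_T\mid\mathcal P_k)\le\mathbb ET\log\mu+o(1).$$
With (8.3), this proves part 1.

Now take $w=M$, and suppose that $\mathcal E(\alpha_M)<\mathcal E(\Gamma)+(1+\delta)\log N$. By (8.3) and the first inequality of (8.2),
$$h_k\ge\log\mu-\frac{4\log N}{M}\qquad(N_1\le k\le2N_1).$$
With (8.1), this shows that $h_k$ varies by $O(M^{-1}\log N)$ over this range. The range contains order $N_1/M$ disjoint intervals of length $2M$. So one of them, $[\ell,\ell+2M]$, satisfies
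$$2M(h_\ell-h_{\ell+2M})=O\big((M/N_1)\log N\big)=o(1).$$

Let the steps of $\tilde X$ form the stationary Markov chain of order $\ell+2M$ whose blocks of $\ell+2M+1$ steps are distributed as those of $X$. The first property is immediate. The mutual information in the second equals $\sum_{i<2M}(h_{\ell+i}-h_{\ell+2M})$, which is $o(1)$.

For the third property, use the first two and then (8.2) and (8.3):
$$\begin{aligned}\Psi&\le I(Y;Z_T\mid\mathcal P_\ell)+o(1)\\&\le H(Y\mid\mathcal P_\ell)-H(Y\mid\alpha_M)+o(1)\\&\le\mathcal E(\alpha_M)-\mathcal E(\Gamma)+o(1).\end{aligned}$$
The last expression is at most $(1+\delta_0)\log M$ for large $N$. ∎

## 9. Step two: the proof of Proposition 7.2

Write $w_j=L^j$ and $M=w_J$. Let $U_j$ be uniform on $[1,w_j]$ and independent of $X$.

### 9.1. The path is forgetful on most scales

Define
$$\beta_j(a)=I\big(X_{[0,a]};Z_{a+U_j}\mid\mathcal F_0\big),\qquad\beta_j=\beta_j\big((L-1)w_j\big).$$
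By stationarity and the chain rule, $\beta_j(a)$ is non-decreasing in $a$.

**Lemma 9.1.** *For $L\ge4$ and $\varepsilon>0$, there is $\delta_0>0$ with the following property. If $J$ is large and $\Psi\le(1+\delta_0)\log M$, then $\sum_{j<J}\beta_j\le\varepsilon J$.*

*Proof.* All entropies in this proof are also conditioned on $\mathcal F_0$. Let $T$ be uniform on $[1,M]$, and write $Z=Z_T$. Set
$$\tau_j=w_j\lfloor(T-1)/w_j\rfloor,\qquad D_j=(\tau_j-\tau_{j+1})/w_j,\qquad\mathcal G_j=(\tau_j,X_{[0,\tau_j]}).$$
The digits $D_j$ are independent and uniform on $[0,L-1]$. Put $e_j=H(D_j\mid Z,\mathcal G_{j+1})$. The chain rule and stationarity give
$$\Psi\ge\sum_{j<J}\Big(\log L-e_j+\frac1L\sum_{i=0}^{L-1}\beta_j(iw_j)\Big).$$
Hence
$$\sum_j\beta_j\le L\Big(\delta_0\log M+\sum_je_j\Big).$$
It suffices to make the average of the $e_j$ as small as we please. We do this by using a second path as a clock.

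*Two auxiliary paths.* Let $X'$ agree with $X$ up to time $T$ and then continue with the conditional law of the process, independently of $Z$. Let $(X'',T'')$ be a fresh sample from the conditional law of $(X,T)$ given $(\mathcal F_0,Z)$. Then $X'$ is independent of $T$, and $X''$ is independent of $T''$. Also, $Z$ is the stretch of $X''$ that begins at time $T''$.

By self-avoidance, $X'$ and $Z$ determine $T$. Therefore $I(X';Z)=\Psi-\log M$.

Given both paths, $T$ and $T''$ determine each other through $X'_T=X''_{T''}$. Given $Z$, the path $X'$ is independent of $(X'',T'')$. It follows that
$$H(T\mid X',X'')=\log M-I(T'';X'\mid X'')\ge\log M-I(X';Z)\ge(1-\delta_0)\log M.\tag{9.1}$$

For $0\le t\le M$, let $\lambda(t)$ be the largest $s\in[1,M]$ with $X''_s\in\{X'_1,\dots,X'_t\}$. Set $\lambda(t)=0$ if there is no such $s$. This function is non-decreasing. Since $X'_1,\dots,X'_{T-1}$ avoid $Z$,
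$$\lambda(T-1)<\lambda(T)=T''.$$
In particular, $\Lambda_j=\lambda(\tau_j+w_j)-\lambda(\tau_j)$ lies in $[1,M]$.

*The clock runs evenly.* For $i<i'$, divide the interval $(\tau_{i'},\tau_{i'}+w_{i'}]$ into cells of length $w_i$. Consider three probability measures on these cells:

- $\pi$ is the law of the cell containing $T$, given $(\mathcal F_0,X',X'',\tau_{i'})$;
- $\kappa$ is proportional to the increments of $\lambda$ over the cells;
- $\upsilon$ is uniform.

Then
$$\begin{aligned}\Delta(i,i')&:=\mathbb E\big[D(\pi\|\kappa)+D(\pi\|\upsilon)\big]\\&=\mathbb E\log\frac{\Lambda_{i'}}{\Lambda_i}+\log\frac{w_{i'}}{w_i}-2H(\tau_i\mid X',X'',\tau_{i'}).\end{aligned}$$
This quantity is non-negative and additive over adjacent intervals of indices. By (9.1), $\Delta(0,J)\le2\delta_0\log M$. By Pinsker's inequality, $\mathbb E\|\kappa-\upsilon\|_1\le2\Delta(i,i')^{1/2}$.

*Reading a digit from the clock.* Fix $m\ge1$. For $m\le j<J-m$, take $i=j-m$ and $i'=j+m+1$, and write $\Delta_j=\Delta(i,i')$. Then $\sum_j\Delta_j\le2(2m+1)\delta_0\log M$.

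Outside an event of probability at most $2L^{3m+2}\Delta_j^{1/2}$, the ratio $\kappa/\upsilon$ is within $L^{-m-1}$ of one on every cell. Outside an event of probability $L^{-m}$, we have $\tau_{j+1}>\tau_{i'}$, so one of the cells ends at $\tau_{j+1}$. When both conditions hold, the number
$$\frac{T''-\lambda(\tau_{j+1})}{\lambda(\tau_{j+1})-\lambda(\tau_{j+1}-w_{j-m})}$$
is within $4$ of the integer $q=(\tau_{j-m}-\tau_{j+1})/w_{j-m}<L^{m+1}$.

This number is a function of $(\mathcal G_{j+1},X'',T'')$. It identifies $D_j=\lfloor q/L^m\rfloor$ unless $q$ is within $4$ of a multiple of $L^m$. We can thus guess $D_j$ with error probability at most
$$10L^{-m}+2L^{3m+2}\Delta_j^{1/2}.$$

By conditional independence, $e_j=H(D_j\mid\mathcal G_{j+1},X'',T'')$. Choose $m$ large, then $\delta_0$ small, and then $J$ large. The average error probability over all $j<J$ is then as small as we please. By Fano's inequality, so is the average of the $e_j$. ∎

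### 9.2. Passing from one scale to the next

Set
$$\iota_j=\iota\big(X_{U_j}\mid\mathcal F_0,S_{w_j}(U_j)\big),\qquad\varphi_j(a)=\mathbb E(\iota_j-a)_+.$$

**Lemma 9.2.** *Fix $\eta\in(0,1/10)$, and let $L$ be large in terms of $\eta$. There is a constant $C_L$ such that the following hold for $j<J$, with*
$$\varepsilon_j=10\eta\log L+C_L(\beta_j+\beta_j^{1/2}).$$

1. *For all $a$, we have $\varphi_{j+1}(a+\log L)\le\varphi_j(a)+\varepsilon_j$.*
2. *For $a\ge\log(3L^2R)$, we have $\varphi_{j+1}(a+\frac12\log L)\le\varphi_j(a)+\varepsilon_j$.*
3. *Either $\mathbb E\,\iota_{j+1}\le\mathbb E\,\iota_j+\frac14\log L+\varepsilon_j$, or else $X_{U_j}$ lies with probability at least $1/7$ in a union of at most $L$ planes determined by $\mathcal F_0$ and $S_{w_{j+1}}(U_j)$.*

*Proof.* Write $w=w_j$, $U=U_j$, $\beta=\beta_j$ and $S=S_{Lw}(U)$. Let $\tilde\iota=\iota(X_U\mid\mathcal F_0,S)$. We write $A\preceq B$ when $\mathbb E(A-B)_+\le C(1+\beta)$.

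*Moving the past closer.* Express $U_{j+1}$ as $Dw+U$, with $D$ uniform on $[0,L-1]$. In the definition of $\iota_{j+1}$, reveal first $D$ and then $X_{[0,Dw]}$. By Lemma 2.1, these steps cost $\log L$ and $\beta$, each up to an additive constant. By stationarity, the resulting variable has the law of $\tilde\iota$. Hence, for every $a$,
$$\varphi_{j+1}(a+\log L)\le\mathbb E(\tilde\iota-a)_++C(1+\beta).\tag{9.2}$$
Since $\tilde\iota\preceq\iota_j$, part 1 follows.

*Sampling blocks.* Let $K=\lfloor L/4\rfloor$. For $1\le i\le K$, take independent variables $V_i$ and $U'_i$. Here $U_i'$ is uniform on $[1,w]$, and $\mathbb P(V_i=t)$ is proportional to $\min\{t+1,w-t\}^2$ for $0\le t<w$. Put
$$s_i=U+3(i-1)w+V_i,\qquad T_i=s_i+U_i',\qquad Y_i=X_{T_i},\qquad S_i=S_w(T_i).$$

Each block $(Y_i,S_i)$ ends before time $s_{i+1}$, and $s_i\le(L-1)w$. Given $\mathcal F_0$ and any fixed value of $U$, each block therefore has mutual information at most $\beta$ with the earlier blocks. By Pinsker's inequality, the joint law of the blocks is within expected total variation $\sqrt{K\beta}$ of the product of its marginals.

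Divide $[1,w]$ into intervals of $\lceil wK^{-1/2-\eta}\rceil$ points, the last possibly shorter. Let $\bar U$ be the first point of the interval containing $U$. It takes at most $\lceil K^{1/2+\eta}\rceil\le L$ values.

The square root of the mass function of $V_i$ is Lipschitz with constant $Cw^{-3/2}$. A shift by $s$ therefore moves this law by Hellinger distance at most $Cs/w$. So replacing $U$ by $\bar U$ changes the law of $(T_1,\dots,T_K)$ by at most $CK^{-\eta}$ in total variation. Given $(\mathcal F_0,\bar U)$, the blocks are thus within expected total variation
$$t=CK^{-\eta}+\sqrt{K\beta}$$
of a product law.

*The gain.* Define $\mathcal D$ as in Section 4, and let $i$ be uniform on $[1,K]$. Put
$$G=\iota(Y_i\mid\mathcal F_0,\bar U,i,S_i)-\iota(Y_i\mid\mathcal F_0,\bar U,i,\mathcal D).$$
Apply Lemma 4.1 to the product law.

The gain is the logarithm of a ratio built from four marginal probabilities. Outside an event of probability at most $Ct$, each of these agrees under the two laws to within a factor of two. We obtain a line $A_2$ and a plane $A_3$, determined by $(\mathcal F_0,\bar U,i,\mathcal D)$, such that
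$$\mathbb P\big(G<(k/2-\eta)\log K-3,\ Y_i\notin A_k\big)\le f:=\epsilon(K)+Ct,\qquad k=2,3.\tag{9.3}$$

Let $\Xi$ consist of $i$ and all the variables $V_l,U_l'$. It is independent of $(X,U)$. Moreover, $(S,\Xi)$ determines $\mathcal D$ and $Y_i-X_U$. Hence $\tilde\iota=\iota(Y_i\mid\mathcal F_0,S,\Xi)$. Lemma 2.1 gives
$$\tilde\iota\preceq\iota(Y_i\mid\mathcal F_0,\bar U,i,S_i)-G+(\tfrac12+\eta)\log L.$$

In the first term on the right, reveal $(U,V_i)$ and then $X_{[0,s_i]}$. The first of these affects the block only through $T_i$. Given $(\bar U,i)$, this time takes at most $3w$ values, and it is uniform on $w$ values once $(U,V_i)$ is known. So the first step carries information at most $\log3$. The second carries at most $\beta$.

The resulting variable $\iota^*$ has the law of $\iota_j$, and
$$\tilde\iota\preceq\iota^*-G+(\tfrac12+\eta)\log L.\tag{9.4}$$
Recall also that $\mathbb E\,G_-\le1$.

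*Part 2.* We bound $\mathbb E(\tilde\iota-a+\frac12\log L)_+$ by considering three events.

- If $G\ge(1-\eta)\log K-3$, then (9.4) bounds the integrand by $(\iota^*-a)_++2\eta\log L$, up to an error of mean $C(1+\beta)$.
- If $Y_i\in A_2$, then $X_U$ lies on one of at most $L$ lines determined by $(\mathcal F_0,S,\Xi)$, one for each value of $\bar U$. These lines contain at most $3LR$ lattice points within distance $R$ of the origin. By Lemma 2.1(3), this event contributes at most one.
- The remaining event has probability at most $f$. On it, (9.4) bounds the integrand by $(\iota^*-a)_++2\log L$, up to an error of mean $C(1+\beta)$.

The total is at most
$$\varphi_j(a)+(2\eta+2f)\log L+C(1+\beta).$$
For large $L$, part 2 now follows from (9.2).

*Part 3.* Let $p=\mathbb P\big(G<(3/2-\eta)\log K-3\big)$. Taking means in (9.2) and (9.4) gives
$$\mathbb E\,\iota_{j+1}\le\mathbb E\,\iota_j+(\tfrac32p+2\eta)\log L+C(1+\beta).$$
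If $p\le1/7+f$, this is the first alternative.

Otherwise, (9.3) gives $\mathbb P(Y_i\in A_3)\ge1/7$. On this event, $X_U$ lies in one of at most $L$ planes determined by $(\mathcal F_0,S,\Xi)$. Fixing a most favourable value of $\Xi$ gives the second alternative. ∎

### 9.3. Summing over the scales

Choose $\eta=10^{-8}$, and then $L$ as in Lemma 9.2. By Lemma 9.1 and the Cauchy–Schwarz inequality, we may choose $\delta_0$ so that
$$\sum_{j<J}\varepsilon_j\le\frac{\sigma}{100}\log M\quad\text{for large }J.$$

Start from $\varphi_0(0)\le\log2d$. Apply Lemma 9.2(1) until the threshold $a$ first reaches $\log(3L^2R)$, and Lemma 9.2(2) thereafter. At scale $j$, the threshold is at most $\frac12\log(3L^3Rw_j)$. Thus, for all $j\le J$,
$$\mathbb E\big(\iota_j-\tfrac12\log(Rw_j)\big)_+\le\frac\sigma{100}\log M+O(1).\tag{9.5}$$

Let $j_0=\lceil(1-\sigma)J\rceil$. Suppose that the second alternative of Lemma 9.2(3) holds for some $j\in[j_0,J-1]$. Then (B) holds with $w=w_j$. Indeed, replacing $S_{w_j}$ by $S_M$ increases the left-hand side of (9.5) by at most one.

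Otherwise, sum the first alternative over these scales and apply (9.5) at $j_0$. We obtain
$$\mathbb E\,\iota_J\le\tfrac12\log(RM)-\tfrac14\log(M/w_{j_0})+\frac\sigma{50}\log M+O(1).$$
For large $M$, this implies (A). ∎

## 10. Step three: completing the proof of Proposition 6.1

We may suppose that $\alpha_M$ fails (7.1). Apply Proposition 7.2 to the path $\tilde X$ of Proposition 7.1, and let $w$ be the resulting scale. Let $T$ be uniform on $[1,w]$. Put
$$v=X_T,\qquad Q=(\mathcal P_\ell,S_M(T)),\qquad b=\max\{2\log R,\tfrac23\log N\}.$$
Note that
$$b\ge\tfrac12\log(RN),\qquad b-\log R\ge\tfrac13\log N.\tag{10.1}$$

The pair $(v,Q)$ has the same law for $X$ as for $\tilde X$. For $\tilde X$, we have $I(v,Q;\mathcal F_0\mid\mathcal P_\ell)=o(1)$. By Lemma 2.1, the bound on $\iota$ in (A) or (B) therefore holds for $\iota(v\mid Q)$, up to an additive constant.

In case (B), Pinsker's inequality lets us resample $\mathcal F_0$ given $\mathcal P_\ell$ at a cost of $o(1)$ in probability. We may then fix a most favourable value of $\mathcal F_0$ for each $\mathcal P_\ell$. So $v$ lies, with probability at least $1/8$, in a union of at most $L$ planes determined by $Q$ alone.

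### 10.1. The switch

Take an independent copy $(\Gamma',T')$ of $(\Gamma,T)$. Let $\alpha,\alpha'$ be the corresponding copies of $\alpha_w$, and define $v',Q'$ from the copy.

Given the two unrooted polygons, choose $g$ uniformly from the set $\Sigma$ of Lemma 3.1. Take an axis provided by that lemma, and choose an offset uniformly. These choices are independent of the roots and of $T,T'$. The logarithm of the number of offsets is at least $b-2\delta\log N-O(1)$.

Slide $g\Gamma'$ into contact with $\Gamma$ at the edge $xy$. Let $\Theta$ be the resulting displacement from the start of $\alpha$ to the start of $g\alpha'$. Given $(\Gamma,T,\Gamma',T',g)$, the vector $\Theta$ determines the offset. Therefore
$$H(\alpha,\alpha',g,\Theta)\ge2H(\alpha)+b-2\delta\log N-O(1).\tag{10.2}$$

Call the configuration *good* if $x$ lies on $\alpha$, at least $M$ steps from its start and at least $\ell$ steps from its end, and $y$ lies on $g\alpha'$ in the same way. The roots are uniform, so the configuration is good with probability $1-O(N^{-\delta/2})$.

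In a good configuration, define two walks:

- $\omega^1$ follows $\alpha$ to $x$, steps to $y$, and then follows $g\alpha'$ to its end;
- $\omega^2$ follows $g\alpha'$ to $y$, steps to $x$, and then follows $\alpha$ to its end.

Each is self-avoiding, because the polygons are disjoint. Their lengths sum to $|\alpha|+|\alpha'|+2$. In any other configuration, put $\omega^1=\alpha$ and $\omega^2=\alpha'$.

Both walks have length at most $4N$. The index of $x$ along $\Gamma$ is uniform on at least $N$ values, given the unrooted polygons and all the other choices. Hence both walks satisfy the second bound in (7.1).

### 10.2. Undoing the switch

In a good configuration, the ends of the step sequences $\omega^1,\omega^2$, together with $g$, determine $Q$ and $Q'$. They also determine $v+gv'$, which is minus the sum of all the steps of the two walks.

The vector $v$ runs from the end of $\omega^2$ to the start of $\omega^1$. Once it is known, we can place the two walks relative to each other. They then share exactly the vertices $x$ and $y$, which $\omega^1$ visits in that order. So $(\omega^1,\omega^2,g,v)$ determines $(\alpha,\alpha',\Theta)$.

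Put
$$H_*=\mathbb P(\text{good})\,H(v\mid\omega^1,\omega^2,g,\text{good}).$$
Recording $g$, and whether the configuration is good, costs $O(1)$. Recording $\Theta$ in the other configurations costs $O(N^{-\delta/2}\log N)$. Thus (10.2) and Proposition 7.1(1) give
$$\mathcal E(\omega^1)+\mathcal E(\omega^2)\ge2\mathcal E(\Gamma)+2\log w+b-H_*-2\delta\log N-O(1).\tag{10.3}$$

In case (A), we have $w=M$. Gibbs' inequality and (10.1) yield
$$H_*\le\mathbb E\,\iota(v\mid Q)\le b-\frac\sigma5\log M+O(1).\tag{10.4}$$

In case (B), both $v$ and $v'$ lie in their respective unions of planes with probability at least $1/64$. Given this, Lemma 3.1(2) shows that, with probability at least $1/18$, a plane containing $v$ is not parallel to the image under $g$ of a plane containing $v'$.

Since $v+gv'$ is known, $v$ then lies on one of at most $L^2$ lines determined by $(\omega^1,\omega^2,g)$. These lines contain at most $3L^2R$ possible values of $v$. For large $N$, this occurs in a good configuration with probability at least $1/1200$.

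Record whether it occurs. If it does, apply Gibbs' inequality with the uniform law on those values. If it does not, use the conditional law of $v$ given $Q$. By (B) and (10.1),
$$\begin{aligned}H_*&\le b-\frac{b-\log R}{1200}+\frac\sigma{20}\log M+O(1)\\&\le b-\Big(\frac1{3600}-\frac\sigma{20}\Big)\log N+O(1).\end{aligned}\tag{10.5}$$
In this case $\log w\ge(1-\sigma)\log M$.

Finally, $\log M=(1-\delta)\log N+O(1)$, with $\sigma=10^{-4}$ and $\delta\le10^{-7}$. Substituting (10.4) or (10.5) into (10.3) gives, for large $N$,
$$\mathcal E(\omega^1)+\mathcal E(\omega^2)\ge2\mathcal E(\Gamma)+\Big(2+\frac\sigma6\Big)\log N .$$
Since $\sigma/6>2\delta$, one of $\omega^1$ and $\omega^2$ satisfies (7.1). This proves Proposition 6.1, and with it Theorem 1.1. ∎
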